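\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb,amscd}

\theoremstyle{plain}
\newtheorem{defi}{Definition}[subsection]
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{thm}[defi]{Theorem}
\newtheorem{cor}[defi]{Corollary}
\newtheorem{exa}[defi]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\W}{\mathbb{W}}
\newcommand{\Zh}{\widehat{\mathbb{Z}}}
\newcommand{\D}{\mathsf{D}}
\newcommand{\Spc}{\mathsf{Spc}}
\newcommand{\Fin}{\mathsf{Fin}}
\newcommand{\Coalg}{\mathsf{Coalg}}
\newcommand{\Fun}{\mathsf{Fun}}
\newcommand{\Map}{\mathit{Map}}
\newcommand{\Fib}{\mathit{Fib}}
\newcommand{\pt}{\mathit{Pt}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\Spec}{\mathrm{Spec}\,}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\title{Integral Homotopy Theory and Tensor Differential Graded Categories}
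\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every space is determined up to weak homotopy equivalence by its tensor dg-category of local systems of complexes of abelian groups. Nothing is assumed about the fundamental group or the higher homotopy groups. This extends Mandell's theorem on integral cochains to all spaces, and the method proves the conjecture of Rivera, Wierstra and Zeinalian on the simplicial coalgebra of integral chains. We also construct an integral domain over which the theory is fully faithful. Over this ring, nilpotent spaces of finite type embed into $E_\infty$-algebras, and pointed connected spaces with any fundamental group and finitely generated higher homotopy groups embed into tensor dg-categories with fiber functors.
\end{abstract}

\begin{center}
\textit{Keywords: integral homotopy theory, non-simply connected space,\\ dg-category, $E_\infty$-coalgebra.}
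\end{center}

\section{Introduction}

Sullivan \cite{sul} showed that the rational homotopy type of a simply connected space of finite type is the same thing as its commutative dg-algebra of polynomial forms. This model loses two things, the fundamental group and the torsion.

To restore the fundamental group, Moriya \cite{mo1} replaced the algebra by the closed tensor dg-category of local systems of finite rank. He proved an equivalence theorem for spaces with finite fundamental group. For infinite groups this category describes To\"en's schematic homotopy type \cite{mo2,to1}, which can be much coarser than the space. For instance, Higman's group is acyclic and has no non-trivial representation of finite dimension, so its classifying space cannot be told from a point. Another approach, which carries the fundamental group along as part of the data, is that of G\'omez-Tato, Halperin and Tanr\'e \cite{ght}.

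The torsion was restored by Mandell \cite{ma1,ma2}. Two nilpotent spaces of finite type are equivalent if their integral cochains are equivalent as $E_\infty$-algebras. The cochain functor is faithful but not full. Fully faithful models, again under nilpotence and finiteness conditions, were obtained by Yuan \cite{yuan}, Horel \cite{horel} and Antieau \cite{ant}, who add Frobenius or binomial operations to the multiplication.

Here we restore both at once. To a space $X$ and a commutative ring $R$ we attach the tensor dg-category
\[
T_R(X)=\Fun(X,\D(R))
\]
of all local systems of complexes of $R$-modules, with the pointwise tensor product. We write $T(X)=T_\Z(X)$. Compared with \cite{mo1}, we allow local systems of infinite rank, and commutativity is understood up to coherent homotopy.

\subsubsection{Main results}

The first result says that $T(X)$ is a complete invariant.

\begin{thm}[Theorem \ref{reconstruction}]\label{result1}
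\textup{(1)} Two spaces $X,Y$ are equivalent if and only if $T(X)$ and $T(Y)$ are equivalent as tensor dg-categories.\\
\textup{(2)} If $X$ and $Y$ are connected, the map
\[
\Map(X,Y)\longrightarrow \Map^{\otimes}(T(Y),T(X)),\qquad f\mapsto f^*,
\]
has a left inverse which carries equivalences to equivalences.
\end{thm}

The second result says that, for a suitable ring, one obtains full faithfulness without adding any operations.

\begin{thm}[Theorem \ref{fullyfaithful}]\label{result2}
There is an integral domain $\Lambda$ of characteristic $0$ with the following properties.\\
\textup{(1)} The functor $X\mapsto C^*(X;\Lambda)$ is fully faithful from nilpotent spaces of finite type to $E_\infty$-$\Lambda$-algebras.\\
\textup{(2)} The functor $X\mapsto T_\Lambda(X)$ is fully faithful from pointed connected spaces with $\pi_n$ finitely generated for all $n\geq 2$ to tensor dg-categories over $\Lambda$ with fiber functors. The fundamental group is arbitrary.
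\end{thm}

The ring $\Lambda$ has $\Lambda/p\cong\overline{\F}_p$ for every prime $p$, and $\Lambda\otimes\Q$ is a polynomial ring over $\Q$. Its construction uses the axiom of choice. We do not describe the essential images of these functors.

The proofs rest on three observations.
\begin{itemize}
\item The space of points of a coalgebra can be defined with coefficients in a lax monoidal functor rather than a ring. All corners of the arithmetic square of a complex are functors of this kind, so the square can be used without finiteness conditions.
\item Over $\Z$, the Frobenius at each prime contributes a circle of extra points. Rationally this circle can be contracted, by one homotopy which does not depend on the space.
\item Every fiber functor of $T(Y)$ defines a $\pi_1(Y)$-torsor over $\Spec\Z$, and such a torsor is trivial by Minkowski's theorem.
\end{itemize}

\subsubsection{Relation with coalgebras of chains}

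Let $\Z[Y]$ be the chain complex of $Y$, regarded as an $E_\infty$-coalgebra. For simply connected $Y$ let $\wh Y$ be the product of its $p$-completions, and let $L$ denote the free loop space. Theorem \ref{result1} is deduced from the following computation.

\begin{thm}[Theorem \ref{points}, Corollary \ref{equivariant}]\label{result3}
Let $X$ be any space and $Y$ any simply connected space. There is a natural equivalence
\[
\Map_{\Coalg}(\Z[X],\Z[Y])\simeq \Map(X,\,Y\times_{\wh Y}L\wh Y).
\]
A simply connected space with an action of a group is determined by its equivariant coalgebra of integral chains.
\end{thm}

Rivera, Wierstra and Zeinalian \cite{rwz} studied the simplicial cocommutative coalgebra of chains, up to maps inducing quasi-isomorphisms of cobar constructions. They showed that over fields it determines the homotopy type rationally and one prime at a time; see also \cite{rr}. They conjectured that over $\Z$ it determines the homotopy type, and proved this when the universal covering is of finite type. That hypothesis already fails for $S^1\vee S^2$.

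\begin{thm}[Theorem \ref{simplicial}]\label{result4}
The conjecture of Rivera, Wierstra and Zeinalian is true.
\end{thm}

\subsubsection{Organization of the paper}

Section 2 deals with simply connected spaces. We define points with coefficients in \ref{prelim}, compute them rationally in \ref{rational} and $p$-adically in \ref{padic}, and prove Theorem \ref{result3} in \ref{gluing}. Section 3 brings in the fundamental group. Theorem \ref{result1} is proved in \ref{torsors} and \ref{recon}, Theorem \ref{result4} in \ref{simp}, and Theorem \ref{result2} in \ref{ring}.

\subsubsection{Background}

The search for a model of all homotopy types in linear algebra over $\Z$ goes back to the schematization problem of Grothendieck \cite{gro}. For its versions over a field and their use in Hodge theory see \cite{to1,kpt}.

The idea of gluing rational and $p$-adic information by the arithmetic square is Mandell's \cite{ma2}, as is the appearance of $L\wh Y$. To\"en \cite{to2} made the corresponding computation for cosimplicial rings. Both work in finite type. At a single prime the finiteness condition was removed by Bachmann and Burklund \cite{bb} and by Riedel \cite{riedel}, and we use their results as stated in Theorem \ref{bbr}. What we add is the gluing without finiteness conditions, the recovery of the fundamental group from the bare tensor category, and the ring $\Lambda$.

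\subsection{Notation and terminology}

\subsubsection{dg-categories and coalgebras}

We use the language of $\infty$-categories \cite{ha}. $\Spc$ is the category of spaces and $\Fin$ that of finite sets. $\D(R)$ is the derived category of $R$, with homological grading, and $\D=\D(\Z)$. Tensor products are derived. $\Omega^\infty M$ is the underlying space of a complex $M$.

A \emph{tensor dg-category over $R$} is a presentably symmetric monoidal category $\mathcal C$ with a colimit-preserving symmetric monoidal functor $\D(R)\to\mathcal C$. It is automatically closed. A \emph{tensor functor} is a colimit-preserving symmetric monoidal functor under $\D(R)$, and $\Map^\otimes$ is the space of these. A \emph{fiber functor} is a tensor functor to $\D(R)$. We put $\Fib_R(Y)=\Map^\otimes(T_R(Y),\D(R))$. Since $T_R(X)=\lim_X\D(R)$, we have
\begin{equation}\label{fibadj}
\Map^\otimes(T_R(Y),T_R(X))\simeq\Map(X,\Fib_R(Y)).
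\end{equation}

$\Coalg(\mathcal C)$ is the category of $E_\infty$-coalgebras in $\mathcal C$. A coalgebra $C$ is the same as a symmetric monoidal functor $I\mapsto C^{\otimes I}$ from $\Fin^{op}$ to $\mathcal C$. Finite products of coalgebras are tensor products, and colimits are computed in $\mathcal C$. In particular $\Z[X]=\mathrm{colim}_X\Z$ in $\Coalg(\D)$.

\subsubsection{Completions}

For $M\in\D$ put $M^\wedge=\prod_p\lim_nM\otimes\Z/p^n$. This functor preserves connective complexes. Put
\[
\Zh=\prod_p\Z_p,\qquad \W=\prod_pW(\overline{\F}_p),\qquad \A=\Zh\otimes\Q,\qquad \B=\W\otimes\Q .
\]
The Witt vector Frobenii define an automorphism $\varphi$ of $\W$ and of $\B$. On both rings $\varphi-1$ is surjective, and the kernels are $\Zh$ and $\A$.

We use the following facts about simply connected spaces \cite{bk,ddk}. The space $\wh Y$ is simply connected, and $Y\to\wh Y$ is an isomorphism on homology modulo every prime. Completion preserves fiber sequences of simply connected spaces and connectivity of maps. It carries $\Omega^\infty M$ to $\Omega^\infty M^\wedge$. Finally $Y\simeq Y_\Q\times_{(\wh Y)_\Q}\wh Y$.

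\section{Points of coalgebras}

In this section we compute the space of coalgebra maps $\Z\to\Z[Y]$ for every simply connected space $Y$.

\subsection{Preliminaries}\label{prelim}

\begin{defi}
\textup{(1)} A \textup{coefficient functor} is an exact lax symmetric monoidal functor $\Phi:\D\to\D$ with a monoidal transformation $id\to\Phi$. It is \textup{connective} if it preserves connective complexes, and \textup{rational} if its values lie in $\D(\Q)$.\\
\textup{(2)} The space of \textup{$\Phi$-points} of $C\in\Coalg(\D)$ is the space
\[
\pt_\Phi(C)=\Map_{lax}\bigl(*,\ I\mapsto\Omega^\infty\Phi(C^{\otimes I})\bigr)
\]
of maps of lax symmetric monoidal functors $\Fin^{op}\to\Spc$. For a space $Y$ we write $Y(\Phi)=\pt_\Phi(\Z[Y])$. For an $E_\infty$-$\Z$-algebra $R$ we write $Y(R)=Y(R\otimes-)$.
\end{defi}

Besides the functors $R\otimes-$, we shall use the connective coefficient functors
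\[
\Phi_{\Zh}(M)=M^\wedge,\quad \Phi_\W(M)=(\W\otimes M)^\wedge,\quad \Phi_\A=\Q\otimes\Phi_{\Zh},\quad \Phi_\B=\Q\otimes\Phi_\W .
\]
These four depend only on $M^\wedge$. So for each of them $Y(\Phi)\simeq\wh Y(\Phi)$ when $Y$ is simply connected.

\begin{lem}\label{formal}
\textup{(1)} $\pt_\Phi(C)$ preserves limits in $\Phi$. A cone $C\to C_\alpha$ of coalgebras induces $\pt_\Phi(C)\simeq\lim\pt_\Phi(C_\alpha)$ whenever $\Phi(C^{\otimes I})\simeq\lim\Phi(C_\alpha^{\otimes I})$ for all $I$.\\
\textup{(2)} $Y(R)\simeq\Map_{\Coalg(\D(R))}(R,R[Y])$.\\
\textup{(3)} $\pt_\Phi$ preserves finite products. Hence so does $Y\mapsto Y(\Phi)$.
\end{lem}

\begin{proof}
Limits of lax monoidal functors are computed pointwise, which gives (1).

By the monoidal Grothendieck construction \cite{ramzi}, $\Omega^\infty\Phi$ classifies a symmetric monoidal left fibration $\D_\Phi\to\D$. The space $\pt_\Phi(C)$ is then the space of symmetric monoidal lifts of $C:\Fin^{op}\to\D$ to $\D_\Phi$. In other words, $\pt_\Phi$ classifies the left fibration $\Coalg(\D_\Phi)\to\Coalg(\D)$. For $\Phi=R\otimes-$ we have $\D_\Phi=\D\times_{\D(R)}\D(R)_{R/}$, and (2) follows.

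The category $\Coalg(\D_\Phi)$ has finite products, and the projection preserves them, because they are tensor products. The fiber of $\pt_\Phi(C\otimes C')\to\pt_\Phi(C)\times\pt_\Phi(C')$ over $(x,x')$ is the space of cones on $(x,x')$ lying over the product cone. It has a terminal object, so it is contractible. The empty product is treated in the same way.
\end{proof}

By (2) there is a natural map $Y\to Y(\Z)$. We call the composite $Y\to Y(\Z)\to Y(\Phi)$ the \emph{unit}.

\begin{lem}\label{postnikov}
Let $\Phi$ be connective.\\
\textup{(1)} If $F\to Y\to K$ is a fiber sequence and $K$ is simply connected, then $F(\Phi)\to Y(\Phi)\to K(\Phi)$ is a fiber sequence.\\
\textup{(2)} If $Y$ maps to a tower $\{Y_n\}$ and the connectivity of $Y\to Y_n$ tends to infinity, then $Y(\Phi)\simeq\lim Y_n(\Phi)$.
\end{lem}

\begin{proof}
(2) follows from Lemma \ref{formal}(1), since the connectivity of $\Phi\Z[Y^I]\to\Phi\Z[Y_n^I]$ tends to infinity.

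For (1), let $E^\bullet=Y\times K^\bullet$ be the cosimplicial cobar construction. Its $I$-th power is the cobar construction of $Y^I\to K^I$. By the Eilenberg--Moore theorem \cite{dwyer}, $\Z[F^I]\simeq\Tot\,\Z[(E^\bullet)^I]$. The $s$-th layer of this totalization is $\Z[Y^I]\otimes\overline{\Z}[K^I]^{\otimes s}[-s]$, where the bar denotes reduced chains, and it is $s$-connective. Since $\Phi$ commutes with each partial totalization and preserves connectivity, it commutes with $\Tot$. Lemma \ref{formal} now gives $F(\Phi)\simeq\Tot\bigl(Y(\Phi)\times K(\Phi)^\bullet\bigr)$, which is the fiber of $Y(\Phi)\to K(\Phi)$.
\end{proof}

\subsection{Rational coefficients}\label{rational}

In this subsection $\Phi$ is connective and rational. Such a functor kills every abelian group of finite exponent. It need not kill every torsion group: $\Phi_\A(\Q/\Z)=\A[1]$. We therefore need a uniform form of Serre's computation of the homology of Eilenberg--MacLane spaces.

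Let $M$ be connective and $K=\Omega^\infty M$. The counit $\Z[K]\to M$ and the diagonals give $\Sigma_k$-invariant maps $\Z[K]\to\Z[K]^{\otimes k}\to M^{\otimes k}$, and so a map
\[
\theta_M:\Phi(\Z[K])\longrightarrow\prod_{k\geq0}\Phi(M^{\otimes k})^{h\Sigma_k}.
\]

\begin{lem}\label{serre}
If $M=V[n]$, with $V$ free abelian of any rank and $n\geq2$, then $\theta_M$ is an equivalence.
\end{lem}

\begin{proof}
Let $S_{nk}(V)$ be the group of invariants of $\Sigma_k$ on $V^{\otimes k}$, with the action twisted by the sign if $n$ is odd. Put $S_j(V)=0$ if $n$ does not divide $j$. The maps above induce natural homomorphisms
\[
\kappa_j:H_j(K(V,n);\Z)\longrightarrow S_j(V).
\]
If $V$ has finite rank, both sides are finitely generated, and $\kappa_j$ is a rational isomorphism because $H^*(K(V,n);\Q)$ is a free graded commutative algebra.

As functors of $V$, both sides have vanishing cross effects of order greater than $j$. On the left this holds because an $r$-fold smash product of connected spaces is $(r-1)$-connected. So the kernel and cokernel of $\kappa_j$ on $\Z^r$ are sums of cross effects, each of which is a summand of the value on $\Z^j$. That value is finite. Hence a single integer kills the kernel and cokernel for all $V$ of finite rank, and by filtered colimits for all free $V$. It follows that $\Phi(\kappa_j)$ is an equivalence.

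The inclusion $S_{nk}(V)\to V^{\otimes k}$ and the norm map in the other direction compose to $k!$ and to the norm. Therefore $\Phi(S_{nk}(V)[nk])\simeq\Phi(M^{\otimes k})^{h\Sigma_k}$.

Finally, write $\Z[K]\simeq\bigoplus_jH_j[j]$. By connectivity $\Phi(\Z[K])\simeq\prod_j\Phi(H_j[j])$, and the factors with $j$ not divisible by $n$ vanish. For $l\neq k$ there is no non-zero map $H_{nl}[nl]\to V^{\otimes k}[nk]$, since $n\geq2$. So on homotopy groups $\theta_M$ is the product of the isomorphisms $\Phi(\kappa_{nk})$.
\end{proof}

\begin{prop}\label{em}
Let $M$ have homology in finitely many degrees, all at least $2$, and let $K=\Omega^\infty M$. Then the natural map
\[
K(\Phi)\longrightarrow\Omega^\infty\Phi(\Z[K])\longrightarrow\Omega^\infty\Phi(M)
\]
is an equivalence. Under it the unit corresponds to $\Omega^\infty(M\to\Phi M)$.
\end{prop}

\begin{proof}
The last assertion is the triangle identity for the counit $\Z[K]\to M$.

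The complex $M$ is a finite sum of fibers of maps $V_1[n+1]\to V_0[n+1]$ with $V_0,V_1$ free. By Lemmas \ref{formal}(3) and \ref{postnikov}(1) we may assume $M=V[n]$ with $V$ free.

Let $i:\Sigma\to\Fin^{op}$ be the inclusion of the groupoid of finite sets. Lax symmetric monoidal functors to $\Spc$ are commutative algebras for the Day convolution. On both $\Fun(\Fin^{op},\Spc)$ and $\Fun(\Sigma,\Spc)$ this convolution is given by
\[
(P*P')(I)=\coprod_{I=I_1\sqcup I_2}P(I_1)\times P'(I_2).
\]
So the restriction $i^*$ is symmetric monoidal, and its right adjoint $i_*$ is also a right adjoint on commutative algebras.

Put $P(I)=\Omega^\infty\Phi(\Z[K]^{\otimes I})$ on $\Fin^{op}$ and $N(J)=\Omega^\infty\Phi(M^{\otimes J})$ on $\Sigma$. The counit gives an algebra map $i^*P\to N$, and hence $P\to i_*N$. The formula for right Kan extensions gives
\[
(i_*N)(I)=\prod_{k\geq0}\Bigl(\prod_{\{1,\dots,k\}\to I}\Omega^\infty\Phi(M^{\otimes k})\Bigr)^{h\Sigma_k}
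=\Omega^\infty\prod_{k\geq0}\Phi\bigl((M^{\oplus I})^{\otimes k}\bigr)^{h\Sigma_k},
\]
and $P(I)\to(i_*N)(I)$ is $\Omega^\infty\theta_{M^{\oplus I}}$. This is an equivalence by Lemma \ref{serre}. Therefore
\[
K(\Phi)=\Map_{lax}(*,P)\simeq\Map_{lax}(i^**,N)\simeq N(\{1\}).
\]
The last step holds because the terminal functor on $\Sigma$ is the free commutative algebra on the functor represented by $\{1\}$.
\end{proof}

\begin{cor}\label{rationalization}
For simply connected $Y$, the units $Y\to Y(\Q)$ and $\wh Y\to\wh Y(\Phi_\A)$ are rationalizations.
\end{cor}

\begin{proof}
The first claim holds for Eilenberg--MacLane spaces by Proposition \ref{em}. It passes to the Postnikov stages $Y_n$ by Lemma \ref{postnikov}(1), and to $Y$ by Lemma \ref{postnikov}(2).

For the second claim use the tower $\{\wh{Y_n}\}$. Here $\wh{Y_n}$ is the fiber of a map $\wh{Y_{n-1}}\to\Omega^\infty M$ with $M=(\pi_n(Y)[n+1])^\wedge$. Since $M$ is complete, $\Phi_\A(M)=\Q\otimes M$, and the same argument applies.
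\end{proof}

\subsection{Complete coefficients}\label{padic}

Bachmann and Burklund proved that chains with coefficients in a separably closed field $k$ of characteristic $p$ embed $p$-complete nilpotent spaces fully faithfully into $E_\infty$-coalgebras over $k$. Riedel proved that $k[Y]$ is a formally \'etale coalgebra for connected $Y$. This means that maps into it from connective coalgebras deform uniquely along trivial square-zero extensions of $k$ by connective modules. We need only the following special cases.

\begin{thm}[\cite{bb,riedel}]\label{bbr}
Let $k=\overline{\F}_p$ and let $Y$ be simply connected.\\
\textup{(1)} If $Y$ is $p$-complete, the unit $Y\to Y(k)$ is an equivalence.\\
\textup{(2)} The projection $Y(k\oplus k[1])\to Y(k)$ is an equivalence.
\end{thm}

\begin{prop}\label{witt}
For simply connected $Y$, the unit $\wh Y\to\wh Y(\Phi_\W)$ is an equivalence.
\end{prop}

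\begin{proof}
Fix $p$ and write $W_n=W(k)/p^n$. Since $W_n\oplus k[1]=W_n\times_k(k\oplus k[1])$, Lemma \ref{formal}(1) and Theorem \ref{bbr}(2) show that $\wh Y(W_n\oplus k[1])\to\wh Y(W_n)$ is an equivalence.

The square-zero extension $W_{n+1}\to W_n$ is the pullback of two sections $W_n\to W_n\oplus k[1]$ of the projection. Both sections induce equivalences on points, so $\wh Y(W_{n+1})\simeq\wh Y(W_n)$. As $\Phi_\W=\prod_p\lim_nW_n\otimes-$, we get $\wh Y(\Phi_\W)\simeq\prod_p\wh Y(\overline{\F}_p)$. The projection from $\wh Y$ to the $p$-completion of $Y$ is an equivalence on $\overline{\F}_p$-chains, so Theorem \ref{bbr}(1) finishes the proof.
\end{proof}

\subsection{Integral points}\label{gluing}

We let $\Z$ act on $\Phi_\W$ and $\Phi_\B$ through $\varphi$, and trivially on $\Phi_{\Zh}$ and $\Phi_\A$. Homotopy fixed points for $\Z$ are a finite limit, and for a trivial action they are $(-)^{S^1}$. The natural maps $\Phi_{\Zh}\to\Phi_\W^{h\Z}$ and $\Phi_\A\to\Phi_\B^{h\Z}$ are equivalences. So taking fixed points of $\Phi_{\Zh}\to\Phi_\W$ and $\Phi_\A\to\Phi_\B$ gives a commutative square
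\begin{equation}\label{frobsquare}
\begin{CD}
\Phi_{\Zh}^{S^1}@>>>\Phi_{\Zh}\\
@VVV@VVV\\
\Phi_\A^{S^1}@>m>>\Phi_\A .
\end{CD}
\end{equation}

\begin{lem}\label{circle}
The map $m$ is homotopic, as a map of coefficient functors under $\Phi_\A$, to evaluation at the base point of $S^1$.
\end{lem}

\begin{proof}
The functor $\Phi_\A$ takes values in $\A$-modules, and $\Phi_\A\to\Phi_\B$ factors equivariantly through $\Phi_\A\otimes_\A\B$. Tensor products commute with finite limits. Hence $m$ is obtained by applying $\Phi_\A\otimes_\A-$ to the $\A$-algebra map $\A^{S^1}\to\B^{h\Z}\simeq\A$. In the same way, evaluation comes from the evaluation $\A^{S^1}\to\A$.

Since $\A$ contains $\Q$, the algebra $\A^{S^1}$ is the free $E_\infty$-$\A$-algebra on one generator of degree $-1$. The space of $\A$-algebra maps $\A^{S^1}\to\A$ is therefore $\Omega^\infty\A[1]$, which is connected.
\end{proof}

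We fix such a homotopy once and for all.

\begin{thm}\label{points}
There is an equivalence $Y(\Z)\simeq Y\times_{\wh Y}L\wh Y$, natural in the simply connected space $Y$. The resulting projection $r:Y(\Z)\to Y$ has the following properties.\\
\textup{(1)} It is a natural left inverse of the unit.\\
\textup{(2)} For $\Phi=\Q\otimes-$ and for $\Phi=\Phi_\W$, the composite of $r$ with the unit $Y\to Y(\Phi)$ is the map $Y(\Z)\to Y(\Phi)$ given by change of coefficients.
\end{thm}

\begin{proof}
Every complex $M$ is the pullback of $\Q\otimes M\to\Phi_\A M\leftarrow\Phi_{\Zh}M$. By Lemma \ref{formal}(1),
\begin{equation}\label{fracture}
Y(\Z)\simeq Y(\Q)\times_{\wh Y(\Phi_\A)}\wh Y(\Phi_{\Zh}).
\end{equation}

The composite $\wh Y\to\wh Y(\Phi_{\Zh})\to\wh Y(\Phi_\W)$ is $\Z$-equivariant, with trivial action on the first two terms. It is an equivalence by Proposition \ref{witt}. Taking fixed points, we obtain an equivalence
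\[
e:L\wh Y\longrightarrow\wh Y(\Phi_{\Zh}^{S^1})\longrightarrow\wh Y(\Phi_{\Zh}).
\]
Its restriction to constant loops is the unit. Its composite with the map to $\wh Y(\Phi_\W)\simeq\wh Y$ is the evaluation $ev:L\wh Y\to\wh Y$.

By \eqref{frobsquare}, the composite of $e$ with $\wh Y(\Phi_{\Zh})\to\wh Y(\Phi_\A)$ is
\[
L\wh Y\longrightarrow L\bigl(\wh Y(\Phi_\A)\bigr)=\wh Y(\Phi_\A^{S^1})\xrightarrow{\ m\ }\wh Y(\Phi_\A).
\]
By Lemma \ref{circle} this is homotopic to $ev$ followed by the unit of $\wh Y$. The homotopy is natural in $Y$, and it is constant on constant loops. So \eqref{fracture} becomes
\[
Y(\Z)\simeq\bigl(Y(\Q)\times_{\wh Y(\Phi_\A)}\wh Y\bigr)\times_{\wh Y}L\wh Y .
\]
By Corollary \ref{rationalization} the term in brackets is $Y_\Q\times_{(\wh Y)_\Q}\wh Y\simeq Y$.

Under these identifications the unit $Y\to Y(\Z)$ is the inclusion of constant loops, which gives (1). The maps to $Y(\Q)$ and to $\wh Y(\Phi_\W)\simeq\wh Y$ factor through the two projections of the term in brackets, which gives (2).
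\end{proof}

Since $\Map_{\Coalg}(\Z[X],\Z[Y])\simeq\Map(X,Y(\Z))$, this proves the formula of Theorem \ref{result3}.

\begin{cor}\label{equivariant}
Let a group $G$ act on simply connected spaces $X$ and $Y$, and let $u:\Z[X]\to\Z[Y]$ be an equivalence in $\Fun(BG,\Coalg(\D))$. Then
\[
f:X\longrightarrow X(\Z)\xrightarrow{\ u\ }Y(\Z)\xrightarrow{\ r\ }Y
\]
is a $G$-equivariant equivalence.
\end{cor}

\begin{proof}
The map $f$ is equivariant because $r$ is natural. Let $\Phi$ be $\Q\otimes-$ or $\Phi_\W$. By Theorem \ref{points}(2), the composite of $f$ with the unit $Y\to Y(\Phi)$ equals the unit $X\to X(\Phi)$ followed by the equivalence $\pt_\Phi(u)$. These units are the rationalizations in the first case and the completions in the second. So $f$ is an isomorphism on homology with coefficients in $\Q$ and in every $\F_p$, hence in $\Z$. Whitehead's theorem applies.
\end{proof}

\begin{exa}
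For $Y=K(\Z,n)$ with $n\geq2$, the homotopy classes of coalgebra maps $\Z[X]\to\Z[Y]$ form the group $H^n(X;\Z)\oplus H^{n-1}(X;\Zh)$. The second summand is Mandell's obstruction to fullness. It will disappear when $\Z$ is replaced by $\Lambda$.
\end{exa}

\section{Reconstruction for arbitrary fundamental group}

We now recover the fundamental group and the equivariant chains of the universal covering from the tensor dg-category, and then apply Corollary \ref{equivariant}.

\subsection{Fiber functors and torsors}\label{torsors}

Let $Y$ be connected, with universal covering $q:\wt Y\to Y$ and covering group $G$. Let $P_Y\in T(Y)$ be the local system $y\mapsto\Z[q^{-1}(y)]$. It is a coalgebra with an action of $G$.

An element $x$ of an ordinary coalgebra is \emph{grouplike} if $\Delta x=x\otimes x$ and $\varepsilon(x)=1$. If $R$ is a domain and $S$ a set, the grouplike elements of $R[S]$ are the elements of $S$. Flat modules form a full symmetric monoidal subcategory of $\D(R)$, so $S(R)\simeq S$.

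\begin{prop}\label{torsor}
For every fiber functor $F:T(Y)\to\D$, the $G$-coalgebra $F(P_Y)$ is equivalent to $\Z[S]$ for a $G$-torsor $S$.
\end{prop}

\begin{proof}
Put $E=F(P_Y)$. We have $(P_Y)_{hG}\simeq\mathbf 1$, and $\wt Y\times G\cong\wt Y\times_Y\wt Y$. Applying $F$, we find that $E_{hG}\simeq\Z$, and that the diagonal and the action give an equivalence
\[
\gamma:E\otimes\Z[G]\longrightarrow E\otimes E .
\]

We shall use the following remark three times. Let $H$ be an ordinary or graded coalgebra over a ring $R$, with a $G$-action for which the corresponding map $\gamma$ is an isomorphism. Let $x\in H$ be grouplike. Then
\begin{equation}\label{trivialize}
R[G]\longrightarrow H,\quad g\mapsto xg,\quad\text{is an isomorphism.}
\end{equation}
Indeed, $\gamma$ is an isomorphism of cofree left $H$-comodules. It restricts to an isomorphism $x\otimes R[G]\to x\otimes H$ of the submodules on which the coaction is $z\mapsto x\otimes z$.

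\emph{Step 1: coefficients in a field.} Let $k$ be an algebraically closed field. The graded coalgebra $H=H_*(k\otimes E)$ is non-zero, since $E_{hG}\simeq\Z$. So it contains a non-zero graded subcoalgebra of finite dimension. In the dual algebra all homogeneous elements of non-zero degree are nilpotent, so this algebra has a homomorphism to $k$ concentrated in degree $0$. Thus $H_0$ has a grouplike element. By \eqref{trivialize}, $H\cong k[G]$, and it is concentrated in degree $0$.

\emph{Step 2: $E$ is a flat abelian group.} By Step 1, $\Q\otimes E$ and all $\F_p\otimes E$ are concentrated in degree $0$. Hence $E_0=H_0(E)$ is torsion-free, $E_{-1}=H_{-1}(E)$ is divisible and torsion, and the other homology groups vanish. There are exact sequences
\[
0\longrightarrow E_0/p\longrightarrow H_0(\F_p\otimes E)\longrightarrow \ker(p:E_{-1}\to E_{-1})\longrightarrow0 .
\]
By the K\"unneth formula $H_0(E^{\otimes I})=E_0^{\otimes I}$, so $E_0$ is a coalgebra. Then $\overline{\F}_p\otimes E_0$ is a $G$-stable subcoalgebra of $\overline{\F}_p[G]$. Subcoalgebras of $\overline{\F}_p[G]$ are spanned by subsets of $G$, so this one is zero or everything. The counit $E_0\to\Z$ is non-zero, as one sees rationally. Thus $E_0$ is not $p$-divisible, and the subcoalgebra is everything. So $E_{-1}$ has no $p$-torsion for any $p$, and $E=E_0$.

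\emph{Step 3: a point over a finite extension.} As a comodule over itself, the flat coalgebra $E$ is a union of subcomodules which are finitely generated groups \cite[\S1.5]{serre}. Take a non-zero one, $V$. The matrix coefficients give a coalgebra map $\mathit{End}(V)^\vee\to E$. Its kernel is a saturated subgroup which is rationally a coideal, so it is a coideal. The quotient $E'$ is a non-zero coalgebra, free of finite rank, and it is cocommutative because $\Q\otimes E'\subset\Q\otimes E$. Its dual $R$ is a finite faithfully flat commutative $\Z$-algebra. The map $E'\to E$ is a grouplike element $x$ of $R\otimes E$, and $R\otimes E\cong R[G]$ by \eqref{trivialize}.

\emph{Step 4: a point over $\Z$.} By Step 3, the fppf sheaf of grouplike elements of $E$ is a torsor over $\Spec\Z$ under the constant group $G$. By descent it is a separated \'etale $\Z$-scheme. The image of $x$ in this scheme is open, because $R$ is flat, and it is finite over $\Z$, because $R$ is finite. So it is a non-empty finite \'etale covering of $\Spec\Z$, and it has a section by Minkowski's theorem. Thus $E$ has a grouplike element, and $E\cong\Z[G]$ by \eqref{trivialize}.
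\end{proof}

\subsection{The reconstruction theorem}\label{recon}

\begin{thm}\label{reconstruction}
\textup{(1)} If $T(X)\simeq T(Y)$ as tensor dg-categories, then $X\simeq Y$.\\
\textup{(2)} For connected $X$ and $Y$, the map $\Map(X,Y)\to\Map^\otimes(T(Y),T(X))$ has a left inverse which carries equivalences to equivalences.
\end{thm}

\begin{proof}
The components of $X$ correspond to the minimal non-zero idempotents of $\pi_0\mathit{End}(\mathbf 1)=\Z^{\pi_0X}$. The factor of $T(X)$ cut out by such an idempotent is the category of that component. So (1) follows from (2).

We construct the left inverse. Let $c_Y:\D\to T(Y)$ be the functor of constant local systems. Its left adjoint $\Gamma_Y=\mathrm{colim}_Y$ is also a left adjoint on coalgebras, since $\Coalg(T(Y))=\Fun(Y,\Coalg(\D))$. We have $\Gamma_YP_Y=\Z[\wt Y]$, and the unit of the adjunction is a map of $G$-coalgebras
\[
\eta:P_Y\longrightarrow c_Y\Z[\wt Y].
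\]
For a fiber functor $F$ we get $F(\eta):F(P_Y)\to\Z[\wt Y]$. By Proposition \ref{torsor} the space of points of $F(P_Y)$ is a $G$-torsor $S_F$. So we obtain $G$-maps
\[
S_F\longrightarrow\wt Y(\Z)\xrightarrow{\ r\ }\wt Y .
\]
Passing to homotopy orbits gives a point of $Y$. The construction is functorial in $F$, so it defines a map $\rho:\Fib_\Z(Y)\to Y$.

If $F=y^*$ for $y\in Y$, then $F(\eta)$ is induced by the inclusion $q^{-1}(y)\subset\wt Y$, naturally in $y$. By Theorem \ref{points}(1), $\rho$ is therefore a left inverse of $Y\to\Fib_\Z(Y)$. In view of \eqref{fibadj}, composition with $\rho$ is the required left inverse.

Now let $F:T(Y)\to T(X)$ be a tensor functor, and $f:X\to Y$ the associated map. Applying Proposition \ref{torsor} at every point of $X$, we see that $F(P_Y)$ is the linearization of a principal $G$-covering $X'\to X$. The map $F(\eta)$ is adjoint to a map of $G$-coalgebras
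\[
u:\Z[X']=\Gamma_XF(P_Y)\longrightarrow\Z[\wt Y].
\]
By construction, $f$ is obtained by taking homotopy orbits of
\[
X'\longrightarrow X'(\Z)\xrightarrow{\ u\ }\wt Y(\Z)\xrightarrow{\ r\ }\wt Y .
\]

Suppose that $F$ is an equivalence. Since $Fc_Y\simeq c_X$, we have $\Gamma_XF\simeq\Gamma_Y$, so $u$ is an equivalence. In particular $X'$ is connected. By Corollary \ref{equivariant} it remains to show that $X'$ is simply connected.

Choose a map of coverings $\wt X\to X'$. It gives a coalgebra map $P_X\to F(P_Y)$, and hence $F^{-1}(P_X)\to P_Y$. By the argument above applied to $F^{-1}$, the source is the linearization of a connected covering $Y'\to Y$. On grouplike elements we get a map of coverings $Y'\to\wt Y$, which must be an isomorphism. So $P_X\simeq F(P_Y)$, and $X'\cong\wt X$.
\end{proof}

\subsection{Simplicial coalgebras}\label{simp}

We consider simplicial cocommutative coalgebras $C$ over $\Z$ with $C_0=\Z$ and all $C_n$ flat. Let $NC$ be the normalized complex with the Alexander--Whitney coproduct, and $\Omega NC$ its cobar construction. A map is an \emph{$\Omega$-quasi-isomorphism} if it induces a quasi-isomorphism on $\Omega N$. For a reduced simplicial set $X$, let $\Z X$ be its linearization.

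\begin{thm}\label{simplicial}
Two reduced Kan complexes $X$ and $Y$ are homotopy equivalent if and only if $\Z X$ and $\Z Y$ are connected by a zigzag of $\Omega$-quasi-isomorphisms.
\end{thm}

\begin{proof}
The ``only if'' part is in \cite{rwz}. For the converse we use the algebraic universal covering introduced there, whose construction we recall.

The ring $H(C)=H_0(\Omega NC)$ is generated by a linear map $\tau:C_1\to H(C)$, subject to
\[
\tau(s_01)=1,\qquad \tau(d_1x)=\sum\tau(d_2x')\,\tau(d_0x'')\quad(x\in C_2),
\]
where $\Delta x=\sum x'\otimes x''$. It is a bialgebra, naturally in $C$, and $\tau$ is a coalgebra map. For $C=\Z X$ it is $\Z[\pi_1X]$. So the zigzag identifies all the bialgebras $H(C)$ which occur in it with $\Z[G]$, where $G=\pi_1X\cong\pi_1Y$.

For such a $C$ put $\wt C_n=C_n\otimes\Z[G]$. Use the faces and degeneracies of $C$, except that the last face is
\[
d_n(x\otimes g)=\sum d_nx'\otimes\tau(d_0^{\,n-1}x'')\,g .
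\]
This is a flat simplicial cocommutative coalgebra with a right action of $G$. For $C=\Z X$ it is $\Z\wt X$. Its normalized complex is the twisted tensor product of $NC$ with $\Z[G]$, which computes $\Z\otimes^{L}_{\Omega NC}\Z[G]$. Hence every map in the zigzag induces a quasi-isomorphism on $\wt C$.

Geometric realization is a symmetric monoidal functor from flat simplicial abelian groups to $\D$. We thus obtain an equivalence $\Z[\wt X]\simeq\Z[\wt Y]$ in $\Fun(BG,\Coalg(\D))$. By Corollary \ref{equivariant}, $\wt X$ and $\wt Y$ are equivariantly equivalent, and so $X\simeq Y$.
\end{proof}

\subsection{A fully faithful theory}\label{ring}

To remove the loops in Theorem \ref{points}, we need a ring whose completion is $\W$ instead of $\Zh$. Its rationalization must then be of exactly the right size for the arithmetic square to give back $\Z$.

\begin{lem}\label{complement}
There is a $\Q$-subalgebra $Q\subset\B$, isomorphic to a polynomial ring, such that $Q+\A=\B$ and $Q\cap\A=\Q$.
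\end{lem}

\begin{proof}
The ring $\B$ has the cardinality $\mathfrak c$ of the continuum. Enumerate it as $(b_\alpha)_{\alpha<\mathfrak c}$. We construct an increasing chain of polynomial subalgebras $Q_\alpha$, of cardinality at most $\max(|\alpha|,\aleph_0)$, such that
\[
Q_\alpha\cap\A=\Q,\qquad b_\alpha\in Q_{\alpha+1}+\A .
\]
Start with $Q_0=\Q$, and take unions at limit ordinals. If $b=b_\alpha$ lies in $Q_\alpha+\A$, put $Q_{\alpha+1}=Q_\alpha$. Suppose that it does not.

For $f=c_nt^n+c_{n-1}t^{n-1}+\cdots\in Q_\alpha[t]$, with $n\geq1$ and $c_n\neq0$, put
\[
g_f(t)=f(b+t)-f^\varphi(\varphi b+t)\in\B[t],
\]
where $f^\varphi$ is obtained by applying $\varphi$ to the coefficients. We claim that $g_f\neq0$. Otherwise its two leading coefficients show that $c_n$ and $nc_nb+c_{n-1}$ are fixed by $\varphi$, so they lie in $\A$. Then $c_n\in Q_\alpha\cap\A=\Q$, and $b\in Q_\alpha+\A$, a contradiction.

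The ring $\B$ embeds in the product of the fields $K_p=W(\overline{\F}_p)[1/p]$. So each $g_f$ has a non-zero image in some $K_p[t]$. There are fewer than $\mathfrak c$ polynomials $f$. For each $p$ we can therefore choose $a_p\in\Z_p$ which is not a root of any non-zero image of a $g_f$ in $K_p[t]$.

Put $a=(a_p)\in\Zh$ and $x=b+a$. For every non-constant $f$ we have $f(x)-\varphi(f(x))=g_f(a)\neq0$, so $f(x)\notin\A$. In particular $f(x)\neq0$. Hence $Q_{\alpha+1}=Q_\alpha[x]$ is a polynomial ring over $Q_\alpha$, it meets $\A$ in $\Q$, and $b\in Q_{\alpha+1}+\A$. The union $Q$ of the chain has the required properties.
\end{proof}

We define
\[
\Lambda=Q\cap\W .
\]
This is a domain, and $\Q\otimes\Lambda=Q$. Since $\A=\Q+\Zh$ and $\Q\cap\Zh=\Z$, Lemma \ref{complement} gives exact sequences
\begin{equation}\label{mv}
0\to\Z\to Q\oplus\Zh\to\B\to0,\qquad 0\to\Z\to\Lambda\oplus\Zh\to\W\to0 .
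\end{equation}
The second shows that $\Lambda/n\cong\W/n$ for all $n\geq1$. Hence $(\Lambda\otimes M)^\wedge\simeq\Phi_\W(M)$.

\begin{prop}\label{lambdapoints}
If $Y$ is nilpotent of finite type, the unit $Y\to Y(\Lambda)$ is an equivalence.
\end{prop}

\begin{proof}
First let $Y=K(\Z,n)$ with $n\geq2$. The arithmetic square of $\Lambda\otimes M$ gives
\[
Y(\Lambda)\simeq Y(Q)\times_{Y(\Phi_\B)}Y(\Phi_\W).
\]
By Propositions \ref{em} and \ref{witt} this is $K(Q,n)\times_{K(\B,n)}K(\Zh,n)$. Both maps are induced by the inclusions into $\B$. For the second, this follows from the description of the unit of $\wh Y=K(\Zh,n)$ in Proposition \ref{em}. By \eqref{mv} the pullback is $K(\Z,n)$, and the unit is an equivalence.

By Lemmas \ref{formal}(3) and \ref{postnikov}(1), the claim follows for $K(A,n)$, with $A$ finitely generated abelian and $n\geq1$. The Postnikov tower of a nilpotent space of finite type can be refined by principal fibrations with such fibers, finitely many in each degree. So Lemma \ref{postnikov} gives the general case.
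\end{proof}

\begin{thm}\label{fullyfaithful}
\textup{(1)} Let $X$ be any space and let $Y$ be nilpotent of finite type. Then $\Map(X,Y)$ is equivalent, by $f\mapsto f^*$, to the space of $E_\infty$-$\Lambda$-algebra maps $C^*(Y;\Lambda)\to C^*(X;\Lambda)$.\\
\textup{(2)} Let $X,Y$ be pointed connected spaces, with $\pi_n(Y)$ finitely generated for all $n\geq2$. Then $\Map_*(X,Y)$ is equivalent, by $f\mapsto f^*$, to the space of tensor functors $T_\Lambda(Y)\to T_\Lambda(X)$ compatible with the fiber functors at the base points.
\end{thm}

\begin{proof}
(1) Consider the complexes $\Lambda\otimes M$, where $M\in\D$ is connective with finitely generated homology in each degree. They are closed under tensor products. Each is a sum of perfect complexes, of which only finitely many meet a given degree. So the duality $\mathit{Hom}(-,\Lambda)$ is symmetric monoidal and fully faithful on them. By Lemma \ref{formal}(2), the space of algebra maps $C^*(Y;\Lambda)\to\Lambda$ is therefore $Y(\Lambda)$, which is $Y$ by Proposition \ref{lambdapoints}. Now use $C^*(X;\Lambda)=\lim_X\Lambda$.

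(2) Let $y$ be the base point of $Y$. By \eqref{fibadj}, the space of tensor functors in question is $\Map_*(X,\Fib_\Lambda(Y))$. Since $X$ is connected, it suffices to show that $\Omega Y$ is equivalent to the space of monoidal endomorphisms of $y^*$. These are then all invertible.

The functor $\Omega^\infty$ identifies exact lax monoidal functors to spectra with left exact lax monoidal functors to spaces \cite{nik}. A monoidal endomorphism of $y^*$ is automatically $\Lambda$-linear. Indeed, this only asks that it induce the identity on the discrete ring $y^*\mathbf 1=\Lambda$, and that follows from naturality with respect to the endomorphisms of $\mathbf 1$. So we must compute the endomorphisms of the lax monoidal functor $\Omega^\infty y^*$.

This functor is corepresented by the coalgebra $y_!\Lambda$, the left Kan extension of $\Lambda$ along $y$. The Yoneda embedding is symmetric monoidal for the Day convolution \cite[\S4.8.1]{ha}. Hence the space of endomorphisms is
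\[
\Map_{\Coalg}(y_!\Lambda,y_!\Lambda)\simeq\Map_{\Coalg}(\Lambda,\Lambda[\Omega Y])=(\Omega Y)(\Lambda),
\]
and the map to it from $\Omega Y$ is the unit.

As a space, $\Omega Y\simeq\pi_1(Y)\times\Omega\wt Y$. The unit of the discrete factor is an equivalence because $\Lambda$ is a domain. The unit of $\Omega\wt Y$ is an equivalence by Proposition \ref{lambdapoints}, since this space is nilpotent of finite type. Lemma \ref{formal}(3) completes the proof.
\end{proof}

\end{document}
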